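\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fq}{\mathfrak q}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\length}{length}

\begin{document}

\title[Zarankiewicz's problem over arbitrary fields]{Zarankiewicz's problem for algebraic graphs over arbitrary fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Zarankiewicz bound of Fox, Pach, Sheffer, Suk and Zahl holds for algebraic graphs in every dimension and over every field, with one extra term in positive characteristic. In particular, a $K_{s,s}$-free algebraic graph on two sets of $n$ points in $\F^d$ has $\lesssim n^{2d/(d+1)}$ edges if $\F$ has characteristic zero or characteristic at least $n^2$. The main tools are B\'ezout's theorem and an interpolation theorem of Scheja and Storch.
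\end{abstract}

\maketitle

\section{Introduction}

Much of incidence geometry goes back to the theorem of Szemer\'edi and Trotter \cite{ST} that $m$ points and $n$ lines in $\mathbb R^2$ have $\lesssim (mn)^{2/3}+m+n$ incidences. A general form in higher dimensions was found by Fox, Pach, Sheffer, Suk and Zahl \cite{FPSSZ}. Take $m$ points in $\mathbb R^{d_1}$ and $n$ points in $\mathbb R^{d_2}$, and join them by a semi-algebraic relation of bounded complexity. If the resulting graph $G$ contains no $K_{s,s}$, then
\begin{equation}\label{real}
|G|\lesssim m^{\frac{d_2(d_1-1)}{d_1d_2-1}}\,n^{\frac{d_1(d_2-1)}{d_1d_2-1}}+m+n.
\end{equation}
Their proof loses an $\varepsilon$ in the exponent, which was removed by Tidor and Yu \cite{TY}. Both proofs use polynomial partitioning, and so depend on the topology of $\mathbb R$.

Less is known over other fields. Over $\mathbb C$ the planar theory is due to T\'oth \cite{To}, Zahl \cite{Za}, and Sheffer, Szab\'o and Zahl \cite{SSZ}. In higher dimensions Elekes and Szab\'o \cite{ES} proved a bound with weaker exponents, and identifying $\mathbb C$ with $\mathbb R^2$ gives \eqref{real} only with $d_1$ and $d_2$ doubled. Over an arbitrary field, Milojevi\'c, Sudakov and Tomon \cite{MST} showed that for $m=n$ and $d_1=d_2=d$ one has
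$$|G|\lesssim n^{2-1/d},$$
and that this is attained over suitable finite fields. The exponent in \eqref{real} is then $2-2/(d+1)$. Bounds of Szemer\'edi--Trotter type for certain valued fields of positive characteristic were given by Bays and Martin \cite{BM} and by Tartarotti \cite{Ta}. Very recently Lewko \cite{Le} and, independently, Miao and Xie \cite{MX} proved that $m$ points and $n$ lines over any field of characteristic $p$ have
$$\lesssim (mn)^{2/3}+m+n+\frac{mn}{p}$$
incidences. Le Quang-Ham \cite{LQ} extended their method to planar algebraic graphs.

This leaves the problem of whether \eqref{real} holds in all dimensions for algebraic graphs over an arbitrary field, when the characteristic is zero or large. As far as we know it was open even over $\mathbb C$. In this paper we show that it does. Namely, if $d=\min(d_1,d_2)\ge2$, then every $K_{s,s}$-free algebraic graph of bounded complexity over a field of characteristic $p$ satisfies
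$$|G|\lesssim m^{\frac{d_2(d_1-1)}{d_1d_2-1}}\,n^{\frac{d_1(d_2-1)}{d_1d_2-1}}+m+n+\frac{mn}{p^{1/(d-1)}},$$
and the last term is absent in characteristic zero (Theorem \ref{main}).

Our proof has a parallel in an argument of Shen \cite{Sh} on the sum-product problem for polynomials. There, B\'ezout's theorem controls the incidences unless two curves have a common component. A theorem of Stein \cite{St} confines the common components to a few fibres, which are then discarded. We also have to control common components. In higher dimensions, however, the common components can have any dimension and very large degree, and Stein's theorem does not apply. Its part is played by Theorem \ref{blocks}, where we show that a common component is negligible outside a bounded number of fibres.

Two ideas are borrowed. Auxiliary polynomials that vanish to high order along the hypersurfaces of the family come from \cite{Le,MX}. The choice of a component that is stable under differentiation comes from Philippon's zero estimates \cite{Ph}.

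\section{Algebraic Preliminaries}

Fix integers $d_1,d_2\ge2$ and $s,t\ge1$, and put $D=d_1+d_2$. The notation $U\lesssim V$ means that $U\le CV$ with $C$ depending only on $d_1,d_2,s,t$. Enlarging the field does not change a graph, so we assume that $\F$ is algebraically closed. Its characteristic is $p$, with $p=\infty$ in characteristic zero. Points of $\F^D$ are written $(x,y)$ with $x\in\F^{d_1}$ and $y\in\F^{d_2}$. Throughout, $P\subset\F^{d_1}$ and $Q\subset\F^{d_2}$ have $m$ and $n$ elements, and a bipartite graph is identified with its edge set.

\begin{definition}
A graph $G\subset P\times Q$ is \emph{algebraic of complexity $t$} if there are polynomials $f_1,\dots,f_t\in\F[x,y]$ of degree at most $t$ such that whether $(x,y)\in G$ depends only on which of the $f_i$ vanish at $(x,y)$.
\end{definition}

\begin{definition}
A polynomial has \emph{bidegree at most $(a,b)$} if it has degree at most $a$ in $x$ and at most $b$ in $y$. Let $X\subset\F^D$ be an irreducible variety of dimension $w$. Let $\overline X$ be its closure in $\mathbb P^{d_1}\times\mathbb P^{d_2}$, and let $H_1,H_2$ be the two hyperplane classes. We put
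$$[X]_j=H_1^{w-j}H_2^{j}\cdot\overline X,\qquad \deg_{a,b}X=\sum_{j=0}^w\binom wj a^{w-j}b^j[X]_j .$$
Thus $\deg_{a,b}X=(aH_1+bH_2)^w\cdot\overline X$. We write $X_x=\{y:(x,y)\in X\}$, and $e_j(X_x)$ for the sum of the degrees of the $j$-dimensional irreducible components of $X_x$.
\end{definition}

The numbers $[X]_j$ are non-negative. If the closure $Y$ of the projection of $X$ to $\F^{d_2}$ has dimension $l$, then $[X]_l\ge\deg Y$.

\begin{definition}
For a finite set $T\subset\F^{d_1}$ and an irreducible curve $C\subset\F^{d_1}$, put $\wt_C(T)=\sum_{x\in T\cap C}\mult_xC$. We call $T$ \emph{$\Delta$-sparse} if $\wt_C(T)\le\Delta\deg C$ for every such $C$.
\end{definition}

We use B\'ezout's theorem in three standard forms, see \cite[Chapters 8 and 12]{Fu}.

\begin{theorem}[B\'ezout]\label{bezout}\leavevmode
\begin{enumerate}
\item[(i)] Let $X\subset\F^D$ be irreducible of dimension $w$, and let $S_i$ have bidegree at most $(a_i,b_i)$ for $1\le i\le w$. The sum of $\prod_i\ord_zS_i$ over the isolated points $z$ of $X\cap\{S_1=\dots=S_w=0\}$ is at most $\prod_i(a_iH_1+b_iH_2)\cdot\overline X$.
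\item[(ii)] Let $S\in\F[x]$ have degree at most $a$ and not vanish identically on the irreducible curve $C$. If $S|_C\in\fm_x^\mu$ for all $x\in T\cap C$, then $\mu\wt_C(T)\le a\deg C$.
\item[(iii)] Over any field, consider the common zeros of a nonzero polynomial of degree at most $t$ and further polynomials of degree at most $a$. An irreducible component of codimension $c+1$ has degree at most $ta^c$.
\end{enumerate}
\end{theorem}

For $Z\subset\F^{d_2}$, let $\Hilb(Z,e)$ be the dimension of the space of restrictions to $Z$ of the polynomials of degree at most $e$. It is monotone and subadditive in $Z$.

\begin{theorem}[Chardin \cite{Ch}]\label{chardin}
If $Z$ is irreducible of dimension $j$, then $\Hilb(Z,e)\le\binom{e+j}{j}\deg Z$.
\end{theorem}

The next statement is a form of Kleiman's theorem \cite{Kl} that the sum of a nef class and an ample class is ample.

\begin{theorem}\label{kleiman}
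Let $\Delta\ge1$ be an integer and let $T$ be $\Delta$-sparse. For all large $\nu$, the polynomials in $\F[x]$ of degree at most $2\Delta\nu$ that vanish to order at least $\nu$ on $T$ have no common zero outside $T$.
\end{theorem}

Indeed, blow up $T$ in $\mathbb P^{d_1}$ and let $\mathcal E$ be the exceptional divisor. Then $\Delta H_1-\mathcal E$ is nef by sparseness, and $NH_1-\mathcal E$ is ample for large $N$. So $2\Delta H_1-\mathcal E$ is ample, and its large multiples have no base points.

Finally we need an interpolation theorem.

\begin{theorem}[Scheja--Storch]\label{interp}
Let $K$ be a field and let $S_1,\dots,S_D\in K[x,y]$ have bidegree at most $(a,b)$. Let $R_1,\dots,R_N$ be the local rings of $K[x,y]/(S_1,\dots,S_D)$ at distinct isolated points. Then the polynomials of bidegree at most $(Da,Db)$ map onto $R=\prod_kR_k$.
\end{theorem}

We recall how this follows from the usual statement. We may assume that $K$ is algebraically closed. Write $z=(x,y)$ and use divided differences to write $S_i(z)-S_i(z')=\sum_jB_{ij}(z,z')(z_j-z_j')$. The determinant $B=\det(B_{ij})$ has bidegree at most $(Da,Db)$ in $z$. The theorem of \cite{SS}, see also \cite{BMP}, says that the image of $B$ in $R_k\otimes R_k$ is a non-degenerate tensor. Its image in $R_k\otimes R_{k'}$ is zero for $k\ne k'$, because the $z_j-z_j'$ annihilate it and generate the unit ideal there. Hence every element of $R$ is obtained by applying a linear functional on $R$ to the variable $z'$ in $B$, which proves the claim.

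\section{Main results}

We will bound the number of edges by counting the linear conditions that they impose on polynomials. The first theorem says that the components of a zero set impose many conditions, whatever their degrees are. Estimates of this kind are due to Chardin and Philippon \cite{CP}. We prove the version that we need.

\begin{theorem}\label{indep}
Let $I\subset\F[x,y]$ be an ideal generated by polynomials of bidegree at most $(a,b)$, where $a,b\ge1$. Let $X_1,\dots,X_N$ be distinct irreducible components of its zero set, all of dimension $w\ge1$. Let $\cO_k$ be the local ring of $\F^D$ at the generic point of $X_k$, and let $\fq_k\subset\cO_k$ be an ideal containing $I$. Then the image in $\prod_k\cO_k/\fq_k$ of the polynomials of bidegree at most $(Da,Db)$ has dimension at least
$$\sum_k\length(\cO_k/\fq_k)\,\deg_{a,b}X_k .$$
\end{theorem}

\begin{proof}
Let $S_1,\dots,S_{D-w}$ be general linear combinations of the generators. They form a system of parameters in each $\cO_k$. Let $h_1,\dots,h_w$ be general polynomials of bidegree at most $(a,b)$. In the projective embedding given by $aH_1+bH_2$, the map $h=(h_1,\dots,h_w)$ is a linear projection. Its centre misses $\overline{X_k}$, since $\overline{X_k}\setminus X_k$ has dimension less than $w$. So the function field $\F(X_k)$ has degree $\deg_{a,b}X_k$ over $K=\F(h_1,\dots,h_w)$.

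Regard $K$ as a rational function field $\F(\tau_1,\dots,\tau_w)$. Then $K[x,y]/(h_1-\tau_1,\dots,h_w-\tau_w)$ is a localization of $\F[x,y]$, and the $\cO_k$ are its local rings at distinct maximal ideals. Apply Theorem \ref{interp} to the $D$ polynomials $S_i$ and $h_j-\tau_j$. It shows that the monomials of bidegree at most $(Da,Db)$ span $\prod_k\cO_k/\fq_k$ over $K$. The dimension of this space over $K$ is the displayed sum, and monomials that are independent over $K$ are independent over $\F$.
\end{proof}

\begin{lemma}\label{sparse}
Let $\Delta\ge1$ be an integer, let $T$ be $\Delta$-sparse, and let $X\subset\F^D$ be irreducible of dimension $w$.
\begin{enumerate}
\item[(a)] For $0\le j\le w$ we have $\sum_{x\in T}e_j(X_x)\le(2\Delta)^{w-j}[X]_j$.
\item[(b)] For each $y_0\in\F^{d_2}$ we have $|\{x\in T:(x,y_0)\in X\}|\le\deg_{2\Delta,1}X$.
\end{enumerate}
\end{lemma}

\begin{proof}
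Let $V$ be the space of polynomials in Theorem \ref{kleiman}. For (a), cut $X$ by $j$ general hyperplanes in $y$. For each $x\in T$ they meet the $j$-dimensional components of $X_x$ in $e_j(X_x)$ points, which lie on no other component of $X_x$. All these points are isolated among the common zeros of $V$ on the section. They remain isolated if we replace $V$ by $w-j$ general members. Now Theorem \ref{bezout}(i) gives $\nu^{w-j}\sum_xe_j(X_x)\le(2\Delta\nu)^{w-j}[X]_j$.

For (b), add to $V$ the $\nu$-th powers of the coordinates of $y-y_0$. The resulting space has bidegree at most $(2\Delta\nu,\nu)$. Its zero set is $T\times\{y_0\}$, and it vanishes there to order at least $\nu$. Apply Theorem \ref{bezout}(i) to $w$ general members.
\end{proof}

From here until Theorem \ref{main}, we fix $f,\varphi,g\in\F[x,y]$ of degree at most $t$, and we assume that
$$G_0=\{(x,y)\in P\times Q: f(x,y)=0,\ \varphi(x,y)\ne0\}$$
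contains no $K_{s,s}$. The next two lemmas are the only places where this assumption is used.

\begin{lemma}\label{cover}
Suppose that $f$ vanishes on $P'\times Q'\subset P\times Q$. Then there is a set of $\lesssim1$ vertices that meets every edge of $G_0\cap(P'\times Q')$.
\end{lemma}

\begin{proof}
It is enough to bound the size of a matching $(x_i,y_i)$. Colour a pair $i<j$ red if $\varphi(x_i,y_j)\ne0$. Otherwise colour it blue if $\varphi(x_j,y_i)\ne0$, and green if both values vanish. A red or blue clique of size $2s$ gives a $K_{s,s}$. A green clique gives an invertible diagonal submatrix of $(\varphi(x_i,y_j))$, and this matrix has rank at most $\binom{t+d_1}{d_1}$. Ramsey's theorem finishes the proof.
\end{proof}

\begin{lemma}\label{curve}
Let $T\subset P$, and let $C$ be an irreducible curve with $\wt_C(T)>s(t+1)\deg C$.
\begin{enumerate}
\item[(a)] Each $x\in T\cap C$ has fewer than $s$ neighbours $y$ in $G_0$ such that $f(\cdot,y)$ vanishes identically on $C$.
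\item[(b)] If each $x\in T$ has at least $r\ge2s$ neighbours in $G_0$, then $\wt_C(T)\le(2tn/r)\deg C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $y_1,\dots,y_s$ are neighbours as in (a). The product $\prod_i\varphi(\cdot,y_i)$ is nonzero at $x$, so its zeros on $C$ have weight at most $st\deg C$. Each point has weight at most $\deg C$, so the product is nonzero at $s$ points of $T\cap C$. These points and the $y_i$ form a $K_{s,s}$, which proves (a).

For (b), consider the $y\in Q$ for which $f(\cdot,y)$ does not vanish identically on $C$. The neighbours of such a $y$ have weight at most $t\deg C$. By (a), each point of $T\cap C$ is a neighbour of at least $r/2$ such $y$.
\end{proof}

We call a graph $G\subset G_0$ \emph{regular} if each of its edges $(x,y)$ satisfies
$$g(x,y)=0,\qquad \partial_{x_1}g(x,y)\ne0,\qquad f(x,\cdot)\not\equiv0.$$
We write $N(y)\subset P$ for the neighbourhood of $y$ in $G$. A \emph{$\Delta$-block} of $G$ is a set of edges $T\times\{y\}\subset G$, together with an irreducible curve $C\supset T$ such that $\wt_C(T)>\frac12\Delta\deg C$. The following theorem is the main step.

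\begin{theorem}\label{blocks}
There are constants $A,\Delta_*\ge1$, depending only on $d_1,d_2,s,t$, with the following property. Let $G$ be regular, let $r\ge2s$, and let $\Delta\ge\Delta_*$ be an integer. Suppose that every $x\in P$ has degree $0$ or at least $r$ in $G$, and that every $N(y)$ is $\Delta$-sparse. Put $\mu=\lceil An/(r\Delta)\rceil$ and assume that
\begin{equation}\label{char}
t(\Delta\mu)^{d_1-1}<p.
\end{equation}
Then the union of all $\Delta$-blocks of $G$ has $\lesssim m\mu^{d_2-1}$ edges.
\end{theorem}

\begin{proof}
We choose $A$ and $\Delta_*$ at the end, and no implied constant depends on them. Put
$$\kappa=2tD,\qquad \Lambda=2\kappa^{D+1},\qquad \delta=\lfloor\Delta\mu/(2\Lambda)\rfloor .$$
We take $\Delta_*\ge\max(2\Lambda,\,2s(t+1))$. Then $\delta\ge\mu$ and $\delta\gtrsim\Delta\mu$, and \eqref{char} gives $(D+1)\mu<p$. For $E\subset G$ let $E_x=\{y:(x,y)\in E\}$ and
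$$H(E)=\sum_{x\in P}\Hilb(E_x,\Lambda\mu).$$
A nonempty set $E_x$ lies on the hypersurface $f(x,\cdot)=0$. So Theorem \ref{chardin} gives $H(E)\lesssim m\mu^{d_2-1}$.

Let $E$ be the union of a family of blocks. We will divide the family into two subfamilies, with unions $E'$ and $E''$, such that
\begin{equation}\label{split}
|E'|\lesssim H(E),\qquad H(E'')\le\tfrac12H(E).
\end{equation}
Repeating this with $E''$ in place of $E$ and summing a geometric series gives $|E|\lesssim H(E)$, which proves the theorem.

\smallskip
\emph{Step 1. The auxiliary polynomials.} Consider the derivations
$$W_k=(\partial_{x_1}g)\,\partial_{x_k}-(\partial_{x_k}g)\,\partial_{x_1},\qquad 2\le k\le d_1 .$$
Each raises the degree in $x$ and the degree in $y$ by at most $t$. A \emph{word} is a composition of the $W_k$, possibly empty. If $(x,y)$ is an edge, then the hypersurface $g(\cdot,y)=0$ is smooth at $x$, and the $W_k$ form a basis of its vector fields near $x$. The \emph{order} of a polynomial $S$ at this edge means the order of vanishing at $x$ of the restriction of $S(\cdot,y)$ to this hypersurface. A word of length $k$ lowers the order by at most $k$. For $k<p$, the order of $S$ is at least $k$ if and only if $W^\alpha S(x,y)=0$ for all the words $W^\alpha=W_2^{\alpha_2}\cdots W_{d_1}^{\alpha_{d_1}}$ with $|\alpha|<k$. This follows by looking at the leading form of the restriction.

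For $0\le i\le D$, let $L_i=\kappa^{i+1}(\delta,\mu)$. Let $\cS_i$ be the space of polynomials of bidegree at most $L_i$ that have order at least $(D+1)\mu$ at every edge of $E$. Membership in $\cS_i$ means that, for each $x\in P$ and each $|\alpha|<(D+1)\mu$, the polynomial $W^\alpha S(x,\cdot)$ vanishes on $E_x$. This polynomial has degree at most $\Lambda\mu$. Hence, inside the polynomials of bidegree at most $L_i$,
\begin{equation}\label{codim}
\operatorname{codim}\cS_i\lesssim\mu^{d_1-1}H(E).
\end{equation}

Let $I_i$ be the ideal generated by all words of length at most $i\mu$ applied to elements of $\cS_i$, and let $Z_i$ be its zero set. These generators have bidegree at most $2L_i$. We have $Z_0\supset Z_1\supset\dots\supset Z_D$. Since $g$ and $f^{(D+1)\mu}$ belong to $\cS_0$, both $f$ and $g$ vanish on $Z_0$.

\smallskip
\emph{Step 2. Common components.} Let $T\times\{y\}$ be a block of the family, with curve $C$. We claim that $C\times\{y\}\subset Z_D$. Since $\wt_C(T)>t\deg C$, the curve $C$ lies on the hypersurface $g(\cdot,y)=0$. A generator of $I_D$ has order at least $\mu$ at each edge of the block, and its degree in $x$ is at most $\Lambda\delta\le\Delta\mu/2$. So it vanishes on $C\times\{y\}$ by Theorem \ref{bezout}(ii).

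Consider the largest dimension of a component of $Z_i$ that contains $C\times\{y\}$. It lies between $1$ and $D-1$ and does not increase with $i$. So it is the same for two consecutive indices $i$ and $i+1$. It follows that some irreducible variety $X\supset C\times\{y\}$ is a component of both $Z_i$ and $Z_{i+1}$. We choose such an $X$ and assign the block to it.

Let $\mathcal X$ be the set of the varieties chosen, and fix one index $i$ as above for each of them. For $X\in\mathcal X$, let $Y$ be the closure of its projection to $\F^{d_2}$, and put
$$w=\dim X,\qquad l=\dim Y,\qquad \|X\|=\mu^l\deg_{\Delta,1}X .$$
The aim of the next step is the inequality
\begin{equation}\label{total}
\sum_{X\in\mathcal X}\|X\|\lesssim H(E).
\end{equation}

\smallskip
\emph{Step 3. Multiplicities.} Fix $X\in\mathcal X$, with index $i$. Note that $\partial_{x_1}g$ does not vanish identically on $X$, because $X$ contains an edge. The generic fibre of $X\to Y$ is an affine variety of dimension $w-l$ over the field $\F(Y)$. It is a component of the zero set of $g$ and the generators of $I_i$, and $g$ is a nonzero polynomial over $\F(Y)$. Its codimension is $c+1$, where
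$$c=d_1-1-(w-l)\ge0 .$$
By Theorem \ref{bezout}(iii) and \eqref{char}, its degree is less than $p$. A general linear projection therefore makes $\F(X)$ an extension of degree less than $p$ of a purely transcendental extension of $\F(Y)$. So $\F(X)$ is separably generated over $\F(Y)$, and the derivations of $\F(X)$ over $\F(Y)$ form a space of dimension $w-l$.

Let $(\cO,\fm)$ be the local ring of $\F^D$ at the generic point of $X$. The $d_1-1$ vector fields $W_k$ are linearly independent over $\F(X)$. A linear combination of them that is tangent to $X$ is a derivation of $\F(X)$ over $\F(Y)$. So the pairing between the $W_k$ and $\fm/\fm^2$ has rank at least $c$. Hence we can find $c$ of the $W_k$, which we call $V_1,\dots,V_c$, and $u_1,\dots,u_c\in\fm$, such that the matrix $(V_ju_k)$ is the identity modulo $\fm$.

Let $\fq$ be the set of $S\in\cO$ that are sent into $\fm$ by every word of length less than $\mu$. It is an ideal by the Leibniz rule. List the multi-indices $\alpha$ with $|\alpha|<\mu$ in order of decreasing $|\alpha|$. The word $V^\alpha$ sends $\fq$ into $\fm$, and it also sends $\cO u^\beta$ into $\fm$ for every earlier $\beta$. On the other hand, $V^\alpha u^\alpha\equiv\alpha!\not\equiv0$ modulo $\fm$. So adjoining the $u^\alpha$ to $\fq$ one at a time gives a strictly increasing chain of ideals, and
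$$\length(\cO/\fq)\ge\binom{\mu-1+c}{c}\gtrsim\mu^c .$$
Since $\delta\gtrsim\Delta\mu$, we get
$$\length(\cO/\fq)\,\deg_{2L_i}X\gtrsim\mu^{c+w}\deg_{\Delta,1}X=\mu^{d_1-1}\|X\| .$$

Because $X\subset Z_{i+1}$, the ideal $\fq$ contains both $I_i$ and $\cS_{i+1}$. Now apply Theorem \ref{indep} to $I_i$ and to all $X\in\mathcal X$ with given values of $i$ and $w$. We have $2DL_i\le L_{i+1}$. So the polynomials of bidegree at most $L_{i+1}$ have an image of dimension $\gtrsim\mu^{d_1-1}\sum\|X\|$ in the product of the rings $\cO/\fq$, and $\cS_{i+1}$ maps to zero. Comparing with \eqref{codim}, and summing over the at most $D^2$ pairs $(i,w)$, we obtain \eqref{total}.

\smallskip
\emph{Step 4. The exceptional fibres.} Fix $X\in\mathcal X$. Call $x\in P$ \emph{full} if $X_x=Y$. Since $f$ vanishes on $X$, Lemma \ref{cover} applies to the set of full points and $Q\cap Y$. It gives sets $P^*\subset P$ and $Q^*\subset Q$ of size $\lesssim1$ with the following property. If $(x,y)\in G_0\cap X$ and $x$ is full, then $x\in P^*$ or $y\in Q^*$.

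A block $T\times\{y\}$ assigned to $X$ goes into the first subfamily if $y\in Q^*$, and into the second otherwise. Let $E'_X$ and $E''_X$ be the corresponding unions. They are contained in $X$. Each $N(y)$ is $\Delta$-sparse, so Lemma \ref{sparse}(b) gives
$$|E'_X|\le|Q^*|\deg_{2\Delta,1}X\lesssim\|X\| .$$
Together with \eqref{total}, this proves the first half of \eqref{split}.

\smallskip
\emph{Step 5. The remaining fibres.} Let $P_X$ be the set of points of $P$ that lie on an edge of $E''_X$. Then $H(E''_X)\le\sum_{x\in P_X}\Hilb(X_x,\Lambda\mu)$.

The full points of $P_X$ belong to $P^*$. If there is one, then $w>l$, since $X$ contains $\{x\}\times Y$ and also a curve on which the first coordinate is not constant. Then $\|X\|\ge\mu^l\Delta[X]_l\ge\mu^l\Delta\deg Y$. By Theorem \ref{chardin}, the full points contribute $\lesssim\|X\|/\Delta$.

For the other points we have $\dim X_x\le l-1$. Fix $j\le l-1$. Let $Q_X$ be the set of $y'\in Q$ for which the function $(x,y)\mapsto f(x,y')$ does not vanish identically on $X$. Let $y'\in Q_X$. The components $X'$ of $X\cap\{f(x,y')=0\}$ have dimension $w-1$ and satisfy $\sum_{X'}[X']_j\le t[X]_j$. If $x\in N(y')$, then every component of $X_x$ is a component of $X'_x$ for some $X'$. Lemma \ref{sparse}(a) therefore gives
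$$\sum_{x\in N(y')}e_j(X_x)\le t(2\Delta)^{w-1-j}[X]_j .$$
Each $x\in P_X$ lies on the curve $C$ of a block assigned to $X$. If $y'\notin Q_X$, then $f(\cdot,y')$ vanishes on $C$. So by Lemma \ref{curve}(a), the point $x$ has at least $r-s\ge r/2$ neighbours in $Q_X$. Summing the last inequality over $y'\in Q_X$, we find that
$$\sum_{x\in P_X}e_j(X_x)\lesssim\frac nr\,\Delta^{w-1-j}[X]_j .$$
By Theorem \ref{chardin}, the points that are not full contribute
$$\lesssim\sum_{j\le l-1}\mu^j\,\frac nr\,\Delta^{w-1-j}[X]_j\le\frac{n}{r\Delta\mu}\,\|X\|\le\frac{\|X\|}{A}.$$

Adding up over $X$ and using \eqref{total}, we get $H(E'')\lesssim(1/A+1/\Delta)H(E)$. The second half of \eqref{split} follows when $A$ and $\Delta_*$ are large enough.
\end{proof}

We can now prove the bound announced in Section 1.

\begin{theorem}\label{main}
Let $\F$ be any field, let $d_1,d_2\ge2$, and put $d=\min(d_1,d_2)$. Let $P\subset\F^{d_1}$ and $Q\subset\F^{d_2}$ have $m$ and $n$ elements. If $G\subset P\times Q$ is algebraic of complexity $t$ and contains no $K_{s,s}$, then
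$$|G|\lesssim m^{\frac{d_2(d_1-1)}{d_1d_2-1}}\,n^{\frac{d_1(d_2-1)}{d_1d_2-1}}+m+n+\frac{mn}{p^{1/(d-1)}} .$$
Here $p$ is the characteristic of $\F$, and the last term is omitted in characteristic zero.
\end{theorem}

We first reduce to regular graphs. By symmetry we may assume that $d=d_1$. The graph is a union of at most $2^t$ graphs, each defined by specifying which of the $f_i$ vanish. For one of these, let $f$ be a general linear combination of the $f_i$ that vanish, and let $\varphi$ be the product of the others. After replacing $t$ by $t^2$, this graph has the form $G_0$. We may assume that $p>t$, since otherwise the bound is trivial.

By Lemma \ref{cover}, there are $\lesssim m+n$ edges $(x,y)$ with $f(x,\cdot)\equiv0$ or $f(\cdot,y)\equiv0$, and we discard them. At any other edge, $f(\cdot,y)$ vanishes at $x$ to an order between $1$ and $t<p$. Hence some derivative $g=\partial_x^\alpha f$ with $|\alpha|<t$ satisfies $g(x,y)=0$ and $\partial_{x_k}g(x,y)\ne0$ for some $k$. We sort the edges according to $(\alpha,k)$ and permute the coordinates. It is then enough to bound a regular graph $G$.

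\begin{proof}
Write $M$ for the first term in the bound. Let $\Delta_0$ be the least power of $2$ that is at least $\Delta_*$ and at least $(m^{d_2}/n)^{1/(d_1d_2-1)}$. Then
\begin{equation}\label{opt}
n\Delta_0^{d_1-1}\lesssim M+n,\qquad m(n/\Delta_0)^{1-1/d_2}\le M .
\end{equation}
Put
$$r=\max\Big(2s,\ (n/\Delta_0)^{1-1/d_2},\ \frac{2t(A+4t)\,n}{p^{1/(d_1-1)}}\Big).$$
To \emph{prune} a graph means to delete all edges at every $x\in P$ of degree less than $r$. We will prune several times. Each $x$ is affected at most once, so at most $mr$ edges are lost in this way altogether.

We begin by pruning $G$. Let $\Delta_1$ be the least power of $2$ that is at least $\Delta_0$ and at least $2tn/r$. By Lemma \ref{curve}(b), every $N(y)$ is now $\Delta_1$-sparse.

Suppose that the current graph has been pruned and that every $N(y)$ is $\Delta$-sparse, where $\Delta$ is a power of $2$ with $\Delta_0<\Delta\le\Delta_1$. Then $\Delta\le4tn/r$. So $\mu=\lceil An/(r\Delta)\rceil$ satisfies $\Delta\mu\le(A+4t)n/r$, and \eqref{char} holds by the choice of $r$. We delete all $\Delta$-blocks. By Theorem \ref{blocks}, this costs
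$$\lesssim m\Big(\frac{n}{r\Delta}\Big)^{d_2-1}$$
edges. Afterwards every $N(y)$ is $\Delta/2$-sparse, since otherwise a $\Delta$-block would remain. We prune again and continue with $\Delta/2$.

At the end every $N(y)$ is $\Delta_0$-sparse. A nonempty $N(y)$ lies on the hypersurface $g(\cdot,y)=0$, which has degree at most $t$. Applying Lemma \ref{sparse}(b) to $\Omega\times\{y\}$ for each component $\Omega$ of this hypersurface, we get $|N(y)|\le t(2\Delta_0)^{d_1-1}$. The costs of the deletions form a geometric series, because $d_2\ge2$. Therefore
$$|G|\lesssim mr+m\Big(\frac{n}{r\Delta_0}\Big)^{d_2-1}+n\Delta_0^{d_1-1}.$$
By the choice of $r$, the middle term is at most $m(n/\Delta_0)^{1-1/d_2}$. The theorem now follows from \eqref{opt}.
\end{proof}

\begin{corollary}
Let $d\ge2$. Suppose that $\F$ has characteristic zero, or that $n\le p^{(d+1)/(2d-2)}$. Then a $K_{s,s}$-free algebraic graph of complexity $t$ on two sets of $n$ points in $\F^d$ has $\lesssim n^{2d/(d+1)}$ edges. In particular, this bound holds for the incidences between $n$ points and $n$ hyperplanes in $\F^d$, and for the unit distances among $n$ points in $\F^d$, whenever the corresponding graph contains no $K_{s,s}$.
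\end{corollary}

\begin{proof}
The hypothesis gives $n^2/p^{1/(d-1)}\le n^{2d/(d+1)}$. Unit distances are defined by the equation $\sum_i(x_i-y_i)^2=1$. Hyperplanes fall into $d$ classes, according to which coefficient of a variable is normalized to $1$, and each class is parametrized by $\F^d$.
\end{proof}

\begin{remark}
Some term involving $p$ is necessary, as the points and lines of $\F_p^2$ show. For $d=2$ our term is $mn/p$, as in \cite{Le}. For $d\ge3$ we do not know whether $p^{1/(d-1)}$ can be replaced by $p$. The loss comes only from the separability argument in Step 3. The exponents in Theorem \ref{main} are those of the real theorem, and we do not claim that they are optimal beyond the case $d_1=d_2=2$.
\end{remark}

\end{document}
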